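\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}\newcommand{\A}{\mathbf A}\newcommand{\TT}{\mathbf T}
\newcommand{\cO}{\mathcal O}\newcommand{\cY}{\mathcal Y}\newcommand{\cF}{\mathcal F}
\newcommand{\g}{\mathfrak g}\newcommand{\bb}{\mathfrak b}
\newcommand{\m}{\mathfrak m}\newcommand{\p}{\mathfrak p}\newcommand{\q}{\mathfrak q}
\newcommand{\wK}{\widetilde K}\newcommand{\wH}{\widetilde H}
\newcommand{\la}{\mathrm{la}}\newcommand{\Fl}{\mathcal F\ell}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Gal}{Gal}
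\DeclareMathOperator{\AI}{AI}\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\cond}{cond}\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\rec}{rec}\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\diag}{diag}
\newtheorem{ithm}{Theorem}\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}

\title[Ramanujan and Sato--Tate in mixed signature]{The Ramanujan and Sato--Tate Conjectures over quadratic extensions of totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $F$ be a quadratic extension of a totally real field, of any signature. We show that the Ramanujan and Sato--Tate conjectures hold for regular algebraic cuspidal automorphic representations of $\GL_2(\A_F)$ of every weight. This was known for $F$ totally real or CM. We prove that all symmetric powers are potentially automorphic, using a classicality theorem for $p$-adic eigenforms on $U(n,n)$ whose Hodge--Tate weights have multiplicity at most two.
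\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a number field and let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_2(\A_F)$. For $F=\Q$ this amounts to a newform of weight at least $2$. Write $\pi^u$ for the unitary twist of $\pi$ by a real power of $|\det|$, and $\alpha_v,\beta_v$ for its Satake parameters. The Ramanujan conjecture asserts that every $\pi^u_v$ is tempered, so that $|\alpha_v|=|\beta_v|=1$. The Sato--Tate conjecture predicts how the classes $\diag(\alpha_v,\beta_v)$ are distributed.

Both are theorems for $F=\Q$ \cite{Del,BLGHT} and for totally real $F$ \cite{Bla,BLGG}. For CM fields they were proved in the lowest weight in \cite{ACC}, in parallel weight by Boxer, Calegari, Gee, Newton and Thorne \cite{BCGNT}, and in all weights by Matsumoto \cite{Mat}. Over other fields, the best general result that we know of is the analytic bound $|\alpha_v|\le q_v^{7/64}$ \cite{BB}.

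A CM field is a totally imaginary quadratic extension of a totally real field $F^+$. In this paper we remove the words ``totally imaginary''. Call a quadratic extension $F/F^+$ \emph{mixed} if $F$ has both real and complex places, that is, if it is neither totally real nor CM.

\begin{ithm}[Ramanujan Conjecture, Theorem \ref{ram}]\label{A}
Let $F$ be any quadratic extension of a totally real field, and let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_2(\A_F)$. Then $\pi^u_v$ is tempered for every finite place $v$.
\end{ithm}

\begin{ithm}[Sato--Tate Conjecture, Theorem \ref{st}]\label{B}
Suppose that $F/F^+$ is mixed and that $\pi$ is not automorphically induced. Let $a$ be the order of the central character of $\pi^u$, which is finite. Then the classes $\diag(\alpha_v,\beta_v)$ are equidistributed for Haar measure in $\{g\in U(2):(\det g)^a=1\}$. In particular, if $a=1$ then $(\alpha_v+\beta_v)/2$ has distribution $\frac2\pi\sqrt{1-x^2}\,dx$.
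\end{ithm}

Both follow from a potential automorphy theorem, whose simplest form is the following.

\begin{ithm}[Potential automorphy of symmetric powers, Theorem \ref{pot}]\label{C}
Let $F$ and $\pi$ be as in Theorem \ref{B}, and let $k\ge1$. There are a CM field $K'$, Galois over $\Q$, and a cuspidal automorphic representation of $\GL_{k+1}(\A_{FK'})$ whose Satake parameter at almost every place $w\mid v$ is $\Sym^k\diag(\alpha_v,\beta_v)^{f(w/v)}$.
\end{ithm}

We use Mok's classification for quasi-split unitary groups \cite{Mok}, both directly and through \cite{FP,BP}. Like other applications of that classification, ours inherits its reliance on the twisted weighted fundamental lemma; see \cite{AGIKMS}.

\subsection{The new ideas in this paper}
The proofs over CM fields patch the Betti cohomology of $\GL_n/F$. They need Galois representations for torsion classes, which are not available over a mixed field. We instead induce a twist of $\Sym^{n-1}$ from $FK$ to a CM field $K$. The result is conjugate self-dual of dimension $2n$, but its Hodge--Tate weights are repeated in pairs. It should therefore occur in the coherent cohomology of the Shimura variety for $U(n,n)$.

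We first place this representation on an eigenvariety. We cannot assume that $\pi$ has ordinary primes. However, locally at a split prime $p$ the representation is a sum of two regular pieces. Twisting one of them moves it, inside the trianguline variety, to a critical point of regular weight. This point is reached by combining \cite{BLGGT} with the companion points of \cite{BHS19}.

The main problem is then classicality. Pan \cite{Pan} showed that in weight one it is governed by the Sen operator. Boxer, Calegari, Gee and Pilloni \cite{BCGP25} extended this to ordinary Siegel forms of weight two, by comparing the Sen operator with a Cousin map. We follow their philosophy, but our weight lies on arbitrarily many walls and our slopes are not small. In place of Cousin maps we use one square-zero operator, built from the action of the centre on the big projective of category $\mathsf O$. Its homology is finite-dimensional (Lemma \ref{dirac}). This turns the absence of classical forms into the exactness of a complex, which contradicts the semisimplicity of the Sen operator.

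For the last step we must know the Galois action on cohomology at a point where the monodromy group is very small. We obtain it from operators provided by Igusa stacks at auxiliary primes (Proposition \ref{typic}).

\subsection{Arithmetic hyperbolic $3$-manifolds}
Let $F$ have exactly one complex place. A quaternion algebra over $F$ ramified at all real places defines a tower of congruence hyperbolic $3$-manifolds. By the Jacquet--Langlands correspondence, Theorem \ref{A} gives:

\begin{ithm}
If $F$ is quadratic over a totally real field, then at each good prime $\p$, every eigenvalue of $T_\p$ on the cuspidal part of $H^1(-,\C)$ of such a manifold has absolute value at most $2N(\p)^{1/2}$.
\end{ithm}

The hypothesis holds for every arithmetic hyperbolic $3$-manifold containing an immersed totally geodesic surface \cite[\S9.5]{MR}. For example, one may take $F=\Q(2^{1/4})$.

\subsection{Related work and limitations}
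Induction from $F$ to $F^+$ is used in \cite{BCGP21} to prove that elliptic curves over such fields are potentially modular. That argument takes place on $\mathrm{GSp}_4$ and does not reach higher symmetric powers.

We do not prove the conjectures for all number fields. For the cubic field of the Weeks manifold, discussed in \cite{BCGNT}, induction gives Hodge--Tate weights of multiplicity three, which coherent cohomology of unitary Shimura varieties does not see.

\subsection{Notation}
We fix $\iota:\overline\Q_p\cong\C$, and $E/\Q_p$ is a sufficiently large finite extension. Frobenius elements are geometric, $\rec^T$ is the Tate-normalized local Langlands correspondence, and the cyclotomic character $\eps$ has Hodge--Tate weight $-1$. An algebraic Hecke character and its $p$-adic realization are given the same name. We write $\eta_{L/K}$ for the character of a quadratic extension, $\cond$ for the conductor exponent, and $\sim$ for the relation ``connects to'' of \cite[\S\S1.3, 1.4]{BLGGT}. For a CM field $K$, we write $K^+$ for its maximal totally real subfield and $\wK$ for its Galois closure over $\Q$.

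\section{A criterion for classicality in singular weight}

The aim of this section is Proposition \ref{crit}, which detects coherent cohomology from completed cohomology. No Galois representations of eigenforms appear in it.

Let $K$ be a CM field containing an imaginary quadratic field in which $p$ splits. Put $N=2n$ and let $G=\operatorname{Res}_{K^+/\Q}U(n,n)$ be quasi-split. Then $G(\Q_p)$ is a product of groups $\GL_N(K_v)$. Let $B\supset T$ be the upper triangular and diagonal subgroups, $B_0$ the group of integral points of $B$, and $T^+\subset T(\Q_p)$ the monoid contracting the unipotent part of $B_0$. Let $\g\supset\bb\supset\mathfrak t$ be the Lie algebras over $\C_p$, $W$ the Weyl group, $\rho_G$ the half sum of positive roots, and $Z$ the centre of $U(\g)$.

\subsection{A square-zero operator on the big projective}
Let $\mathsf O$ be the BGG category of $\g$-modules with algebraic weights. Its objects carry an algebraic action of $B$. For an integral infinitesimal character $\chi$, let $P_\chi$ be the projective cover of the antidominant simple module. It has a filtration in which every Verma module $\Delta(\nu)$ with infinitesimal character $\chi$ occurs once. In the block of the trivial representation we write simply $P$.

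Let $\Lambda$ be the completion of $Z$ at the infinitesimal character of the trivial representation. It is the completed local ring of $\mathfrak t^*$ at $\rho_G$. Translating $\rho_G$ to the origin gives $\Lambda=\C_p[[x_1,\dots,x_m]]$, with the $x_i$ orthonormal for a nondegenerate $W$-invariant form. Put $\mathbb V=\Hom_\g(P,-)$. We need three results of Soergel \cite{Soe}:
\begin{itemize}
\item The homogeneous $W$-invariants of positive degree kill $P$.
\item For $Q$ projective, the $\Lambda$-module $\Hom_\g(Q,P)$ is dual to $\mathbb VQ$.
\item For a wall-crossing functor $\theta_s$ we have $\mathbb V\theta_sQ\cong\Lambda\otimes_{\Lambda^s}\mathbb VQ$.
\end{itemize}
Choose a nonzero finite-dimensional space $S$ with operators $\gamma_i$ satisfying $\gamma_i\gamma_j+\gamma_j\gamma_i=2\delta_{ij}$, and set
\[D=\sum_i x_i\otimes\gamma_i.\]
Since $D^2=\sum x_i^2$, this is a square-zero endomorphism of the $\g$-module $P\otimes S$.

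\begin{lem}\label{dirac}
The homology $\ker D/\im D$ of $P\otimes S$ is a sum of copies of the trivial representation.
\end{lem}
\begin{proof}
Let $Q'$ be the projective cover of a nontrivial simple module in the block. The multiplicity of that module in the homology is the dimension of the homology of $D$ on $\Hom_\g(Q',P)\otimes S$. Now $Q'$ is a summand of $\theta_sQ$ for some simple reflection $s$ and some projective $Q$. After dualizing, it suffices to show that $D$ is exact on $(\Lambda\otimes_{\Lambda^s}\mathbb VQ)\otimes S$.

Change the orthonormal basis so that $s$ negates $x_1$ and fixes the other $x_i$. The operator $\partial f=(f-sf)/2x_1$ is $\Lambda^s$-linear, and $\partial x_1+x_1\partial=1$. Hence $h=\partial\otimes\gamma_1$ satisfies $Dh+hD=1$. So all composition factors of the homology are trivial, and the trivial module has no self-extensions in $\mathsf O$.
\end{proof}

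\subsection{Recollections on completed cohomology}
The Shimura variety of $G$ has dimension $d=n^2[K^+:\Q]$. Its product with a suitable zero-dimensional Shimura variety is of PEL type \cite{RSZ}. Let $\wH^i(U^p)$ be its completed cohomology with coefficients in $E$ and tame level $U^p$. Let $P_\mu$ be the Hodge--Tate parabolic and $\Fl$ its flag variety. The Levi factor $M_\mu$ is a product of copies of $\GL_n\times\GL_n$. Write $W_\mu$ for its Weyl group and $Z_\mu$ for the centre of its enveloping algebra. We choose coordinates in which the Harish-Chandra map $Z\to Z_\mu$ corresponds to the projection $\mathfrak t^*/W_\mu\to\mathfrak t^*/W$.

Let $X$ be the inverse limit of the toroidal compactifications over $\C_p$, taken over all levels and cone decompositions. It is a finite-dimensional spectral space with an action of $G(\A^\infty)$ and an equivariant period map to $\Fl$. Let $\cO$ be the sheaf of functions on $X$ that are locally analytic at $p$ and smooth away from $p$. It is a module over $\cO_{\Fl}$ with a compatible action of $\g$. For a representation $R$ of $P_\mu$, let $\cO(R)$ be its tensor product with the corresponding equivariant bundle on $\Fl$.

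\begin{thm}[Rodr\'iguez Camargo \cite{RC}; see also {\cite[\S4]{BCGP25}}]\label{RC}\leavevmode
\begin{enumerate}
\item $H^i(X,\cO)^{U^p}=\wH^i(U^p)^{\la}\widehat\otimes_E\C_p$.
\item The bundle of nilradicals in $\cO_{\Fl}\otimes\g$ kills $\cO$. Thus, if $R$ is a representation of $M_\mu$, the bundle of Levi algebras acts $\cO_{\Fl}$-linearly on $\cO(R)$. The resulting action of $Z_\mu$ commutes with $\g$ and $G(\A^\infty)$, and extends that of $Z$.
\item Up to a sign and an additive constant, $\mu\in Z_\mu$ acts on the spaces in (1) as the Sen operator.
\item If $R$ is a representation of $M_\mu$, there is a $G(\A^{\infty,p})$-equivariant spectral sequence converging to $H^*(\g,R\Gamma(X,\cO(R)))$. Its terms are the direct limits over all levels of the coherent cohomology of canonical extensions of automorphic vector bundles.
\end{enumerate}
\end{thm}

The bundles in (4) are the tensor products of the bundle attached to $R$ with the sheaves $\Omega^i(\log)$.

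\subsection{The criterion}
Fix $U^p$, a commutative $E$-subalgebra $\TT$ of the tame Hecke algebra, and a maximal ideal $\p\subset\TT$. We say that $\p$ is \emph{coherent} if it occurs, at tame level $U^p$, in the cohomology of the canonical extension of an automorphic vector bundle. Fix also an unramified character $\varphi$ of $T(\Q_p)$. For an algebraic character $\nu$ of $T$, the monoid $T^+$ acts by Hecke operators on
\begin{equation}\label{lie}
H^a\bigl(\bb,\wH^b(U^p)^{\la}\widehat\otimes\C_p\otimes\nu^{-1}\bigr)^{B_0}.
\end{equation}
Let $J^{a,b}(\nu)$ be the generalized eigenspace for $(\p,\varphi)$. It is a $Z_\mu$-module.

\begin{prop}\label{crit}
Let $\lambda\in\mathfrak t^*$ be $W_\mu$-regular and lie over an integral infinitesimal character $\chi$. Suppose that, as $\Delta(\nu)$ runs through the Verma modules with infinitesimal character $\chi$, the only nonzero space $J^{a,b}(\nu)$ is $J^{0,d}(\nu_0)$. Suppose also that the residue field of $Z_\mu$ at $\lambda$ is a direct summand of $J^{0,d}(\nu_0)$. Then $\p$ is coherent.
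\end{prop}
\begin{proof}
We use translation functors for modules over a completed centre \cite{BG,Soe}. For a module $Q$ and a finite-dimensional representation $R$ of a reductive Lie algebra, the centre acts on $Q\otimes R$ in two ways. These actions factor through a fixed algebra, finite over each copy of the centre, whose points are the pairs $(\xi,\xi+\nu)$ with $\nu$ a weight of $R$. So if the centre acts on $Q$ through its completion at $\xi$, then $Q\otimes R$ splits into summands indexed by the points $\xi+\nu$. Translations between regular weights in one chamber are mutually inverse equivalences, and they match the completed centres.

\emph{Step 1: moving off the walls.} Choose a Weyl chamber whose closure contains $\lambda$, and let $\lambda'$ be the point of $W\rho_G$ inside it. Then $\lambda$ and $\lambda'$ lie in the same open chamber for $W_\mu$. Let $R$ be the irreducible representation of $M_\mu$ with extremal weight $\lambda'-\lambda$, and $V'$ that of $G$ with extremal weight $\lambda-\lambda'$. Let $\cO_\lambda$ be the base change of $\cO$ to the completion of $Z_\mu$ at $\lambda$, and let $\cY$ be the summand of $\cO_\lambda(R)$ at $\lambda'$. Locally on $\Fl$, this is a translation for the Levi algebra. The algebra $Z$ acts on $\cY$ through $\Lambda$.

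The sheaf $\cY\otimes V'$ has an equivariant filtration with graded pieces $\cY(R')$, where $R'$ runs through the $M_\mu$-constituents of $V'$. The only weight $\nu$ of $V'$ with $\lambda'+\nu\in W\lambda$ is $\lambda-\lambda'$ \cite[Lem.~7.5]{Hum}. It has multiplicity one and lies in the constituent $R^\vee$. Hence the $\chi$-summand of $\cY\otimes V'$ is the $\lambda$-summand of $\cY(R^\vee)$, which is $\cO_\lambda$. On the other hand, the summand of $P_\chi\otimes V'^\vee$ in the block of the trivial representation is $P$. Write $\Ext_\g(-,\cY)$ for $\Ext_\g(-,R\Gamma(X,\cY))$. Adjunction and flat base change give
\begin{equation}\label{adj}
\Ext^*_\g(P,\cY)=\Ext^*_\g(P_\chi,\cO_\lambda)=\Ext^*_\g(P_\chi,\cO)_\lambda,
\end{equation}
where the last term is the generalized $\lambda$-eigenspace. The action of $\Lambda$ on the left is that of the completion of $Z_\mu$ on the right. These identifications respect $B(\Q_p)\times G(\A^{\infty,p})$.

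\emph{Step 2: a spectral sequence.} Suppose that $\p$ is not coherent. For $Q\in\mathsf O$ put $\cF^j(Q)=(\Ext^j_\g(Q,\cY)^{U^p})_\p$. This is a cohomological functor, since $G(\A^{\infty,p})$ acts smoothly, and it vanishes for large $j$. As $\cY$ is a summand of a flat base change of $\cO(R)$, Theorem \ref{RC}(4) shows that $\cF^*$ kills the trivial representation. By Lemma \ref{dirac}, restriction is an isomorphism $\cF^j(\ker D)\to\cF^j(\im D)$. Call this space $\mathcal A^j$. The sequence $0\to\ker D\to P\otimes S\to\im D\to0$ now gives an exact couple
\[\cdots\to\mathcal A^j\to\cF^j(P)\otimes S\to\mathcal A^j\to\mathcal A^{j+1}\to\cdots.\]
Its spectral sequence has $E_1=\cF^*(P)\otimes S$ and $d_1=D$, and $d_r$ has degree $1-r$. Since $\mathcal A^*$ is bounded, $E_r=0$ for large $r$. Everything commutes with $\TT$ and $B(\Q_p)$.

\emph{Step 3: the finite slope part.} The module $P_\chi$ is a summand of the tensor product of a Verma module and an algebraic representation. So $\Ext_\g^*(P_\chi,\cO)$ is a summand of the $\bb$-hypercohomology of a sheaf of locally analytic representations. As $\bb$ acts null-homotopically on the Chevalley--Eilenberg complex, $B(\Q_p)$ acts smoothly on it. By \eqref{adj}, taking $B_0$-invariants is therefore exact on all the $E_r$.

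Fix a strictly contracting $t\in T^+$ and put $u=U_t-\varphi(t)$. Call a module \emph{small} if it is the sum of a finite-dimensional part on which $u$ is nilpotent and a part on which $u$ is invertible. Small modules are stable under kernels, cokernels and extensions, and passing to the nilpotent part is exact.

The spaces \eqref{lie} are small, by the usual argument for overconvergent cohomology (cf.\ \cite{Urb}). Indeed, Shapiro's lemma identifies them with the cohomology of the Iwahori subgroup in $\wH^b(U^p)\widehat\otimes\mathcal I$, where $\mathcal I$ is the locally analytic induction of $\nu^{-1}$ from $B_0$. By admissibility, this is computed by a complex of finite sums of copies of $\mathcal I$. On that complex $U_t$ is represented by an operator which improves the radius of analyticity, and so is compact.

Using the Verma filtration of $P_\chi$, Theorem \ref{RC}(1) and \eqref{adj}, we see that $E_1^{B_0}$ is small, and that its generalized $(\p,\varphi)$-eigenspace is $J^{0,d}(\nu_0)_\lambda\otimes S$, placed in degree $d$. On this eigenspace $d_r$ vanishes for $r\ge2$ for reasons of degree. So $D$ is exact on it. But by hypothesis it has a nonzero direct summand on which $D=0$, a contradiction.
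\end{proof}

\section{An automorphy lifting theorem in weakly regular weight}

In this section we prove Theorem \ref{alt} by verifying the hypotheses of Proposition \ref{crit}.

\subsection{Preliminaries}
Let $\Pi$ be a unitary cuspidal representation of $\GL_m(\A_K)$, with $K$ a CM field. Its \emph{weights} at an embedding $\tau$ are the coordinates of its infinitesimal character. It is \emph{weakly regular} if they lie in $\frac{m-1}2+\Z$ and each occurs at most twice. It is \emph{odd} if the partial Asai $L$-function $L(s,\Pi,\As^{(-1)^{m-1}})$ has a pole at $s=1$. This implies $\Pi^c\cong\Pi^\vee$.

\begin{thm}[{\cite[\S9]{FP}, \cite[\S6.11]{BP}}]\label{BP}
If $\Pi$ is weakly regular and odd, there is a continuous semisimple $r_\iota(\Pi):G_K\to\GL_m(\overline\Q_p)$ with the following properties.
\begin{enumerate}
\item It is unramified and matches $\rec^T(\Pi_v)$ above every prime $\ell\ne p$ at which $K$ and $\Pi$ are unramified.
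\item Its generalized Hodge--Tate weights are those predicted by the weights of $\Pi$.
\item If $\Pi$ is unramified with distinct Satake parameters at every $v\mid p$, then $r_\iota(\Pi)$ is crystalline there, and its Frobenius eigenvalues match $\rec^T(\Pi_v)$.
\end{enumerate}
\end{thm}

Consider a crystalline representation whose linearized Frobenius has distinct eigenvalues. A \emph{refinement} is an ordering $\varphi_1,\dots,\varphi_N$ of them. It determines a triangulation, with parameter $\delta_i=z^{-\kappa_i}\operatorname{unr}(\varphi_i)$. It is \emph{non-critical} if $\kappa_{\tau,1}\le\dots\le\kappa_{\tau,N}$ for all $\tau$.

A residual representation of $G_K$ is \emph{decomposed generic} if there is a prime $\ell\ne p$, split completely in $K$, above which it is unramified and no two Frobenius eigenvalues have ratio $\ell$.

\subsection{An automorphy lifting theorem}

\begin{thm}\label{alt}
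Let $K$ be a CM field with $K/K^+$ unramified at all finite places. Let $N=2n$, and let $p>2N+2$ split in an imaginary quadratic subfield of $K$, with $\zeta_p\notin K$. Let $r:G_K\to\GL_N(\overline\Z_p)$ be continuous with $r^c\cong r^\vee\eps^{1-N}$, and ramified at only finitely many places, all split over $K^+$. Assume the following.
\begin{enumerate}
\item $\bar r|_{G_{\wK(\zeta_p)}}$ is irreducible and $\bar r$ is decomposed generic. If $\bar r$ is induced from a proper extension of $K$, that extension is $FK$ for a mixed quadratic extension $F/K^+$.
\item For $v\mid p$ we have $r|_{G_{K_v}}=r'_v\oplus r''_v$, where each summand is crystalline with distinct Hodge--Tate weights at each embedding. The ratio of two Frobenius eigenvalues of one summand is never $1$ or $q_v$. The ratio of eigenvalues of different summands is never in $\mu_{p-1}q_v^{\Z}$. Moreover $r|_{G_{K_v}}$ has a non-critical refinement.
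\item For infinitely many $v$ split over $K^+$, the eigenvalues of $\iota r(\Frob_v)$ all have the same absolute value.
\item There is a lift $s$ of $\bar r$, attached to a regular algebraic conjugate self-dual cuspidal representation, such that:
\begin{enumerate}
\item for some $j\in(p-1)\Z$, we have $s|_{G_{K_v}}\sim r'_v\oplus r''_v\eps^j$ for one $v$ in each conjugate pair above $p$;
\item for $v\nmid p$, we have $s|_{G_{K_v}}\sim r|_{G_{K_v}}$ and $\cond(s|_{G_{K_v}})\le\cond(r|_{G_{K_v}})$.
\end{enumerate}
\end{enumerate}
Then $r\cong r_\iota(\Pi)$ for a weakly regular, odd, cuspidal $\Pi$. If $v\nmid p$ is split over $K^+$, then
\begin{equation}\label{lgc}
\iota\mathrm{WD}(r|_{G_{K_v}})^{\mathrm{ss}}\cong\rec^T(\Pi_v)^{\mathrm{ss}},\qquad\cond(\Pi_v)\le\cond(r|_{G_{K_v}}).
\end{equation}
\end{thm}

The proof occupies the rest of the section. Let $\Sigma$ be a finite set of places of $K^+$ split in $K$, containing those above $p$ and those where $r$ ramifies. Choose a place of $K$ above each, as in (4a) above $p$. Let $U^p$ be hyperspecial outside $\Sigma$, and equal to the newvector subgroup of conductor $\cond(r|_{G_{K_v}})$ at $v\in\Sigma$ prime to $p$. To make $U^p$ neat, we add to $\Sigma$ the places above one auxiliary split prime and shrink the level there.

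Let $\TT$ be generated by the spherical operators at split places outside $\Sigma$, together with the elements $\pi_v\mapsto\operatorname{tr}\rec^T(\pi_v)(w)$ of the Bernstein centre, for $v\in\Sigma$ prime to $p$ and $w\in W_{K_v}$. Let $\m$ be the maximal ideal of the integral spherical algebra given by $\bar r$, and put $H=\wH^d(U^p)_\m$.

The degree $[K^+:\Q]$ is even, as $K/K^+$ is unramified. By \cite[Thm.~1.1]{CS} and the irreducibility of $\bar r$, the mod $p$ cohomology localized at $\m$ is interior and lies in degree $d$. Hence $\wH^i(U^p)_\m=0$ for $i\ne d$, and $H$ is a $G(\Z_p)$-summand of a finite sum of copies of $\mathcal C(G(\Z_p),E)$. Its locally algebraic vectors are therefore dense. They come from discrete automorphic representations, whose base changes are cuspidal since $\bar r$ is irreducible. Interpolation gives a lift of $\bar r$ over the completed Hecke algebra $\TT_\m$ of $H$. By density, the above elements of the Bernstein centre act through its traces.

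Let $Y\subset(\operatorname{Spf}\TT_\m)^{\mathrm{rig}}\times\widehat{T(\Q_p)}$ be the support of the dual of the Jacquet module of $H^{\la}$. We normalize the second coordinate as a trianguline parameter. We use the following standard facts (\cite[\S2.3]{Em}, \cite[\S3]{BHS17}), which rest on the above description of $H$ as a $G(\Z_p)$-representation.

A point of algebraic weight has a basis of affinoid neighbourhoods $\Sp A$, finite over polydiscs $\Sp A_0$ in weight space. On $\Sp A$, the dual Jacquet module is a faithful $A$-module $M$, finite projective over $A_0$. Its fibre at a dominant algebraic weight far from the walls comes from locally algebraic vectors, and $A$ acts semisimply on that fibre. The points over such weights, which we call \emph{classical}, are crystalline with non-critical refinements. They are Zariski dense, and $A$ is reduced.

Let $\delta$ be the parameter of the refinements in (2), and put $x=(r,\delta)$.

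\begin{prop}\label{onY}
The point $x$ lies on $Y$.
\end{prop}
\begin{proof}
Let $G'$ be the definite unitary group with $G'(\A^\infty)=G(\A^\infty)$, and $Y'$ its eigenvariety of level $U^p$ at $\m$. Patching gives a Banach representation $\Pi_\infty$ over a space $\mathfrak X_\infty$, the product of a polydisc and the generic fibres of the local lifting rings at $\Sigma$. It also gives a patched eigenvariety $X_p$, which meets the locus of global deformations in $Y'$ \cite[\S3]{BHS17}. We need three results.
\begin{enumerate}
\item[(P1)] $X_p$ is a union of irreducible components of the product of the polydisc, the lifting spaces away from $p$, and the trianguline varieties at $p$ \cite[Thm.~3.21]{BHS17}. A trianguline variety contains, and is smooth at, every pair consisting of a lift and a regular parameter of a triangulation of it \cite[Thm.~2.6]{BHS17}. A parameter is regular if no ratio $\delta_i/\delta_{i'}$ with $i\neq i'$ has the form $z^k$ or $z^k|z|_v$.
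\item[(P2)] In a fixed regular weight, consider the crystalline points $y\in\mathfrak X_\infty$ at which $\Pi_\infty[y]$ contains the corresponding algebraic representation of $G'(\Z_p)$. They form a union of irreducible components of the crystalline locus \cite[Lem.~4.18]{CEGGPS}.
\item[(P3)] If $y$ is such a point and no ratio of two of its Frobenius eigenvalues at a place $v\mid p$ is $1$ or $q_v$, then $(y,\delta')\in X_p$ for the parameter $\delta'$ of every triangulation, critical or not. This is the companion point theorem on the patched eigenvariety, established in the proof of \cite[Thm.~5.3.3]{BHS19}; see also \cite[\S4]{Wu}.
\end{enumerate}

By \cite{Lab} and (4b), $s$ comes from $G'$ at level $U^p$. For $v\nmid p$ it lies on a unique component $\mathcal C_v$ of the lifting space, by local-global compatibility and \cite[Lem.~1.3.2]{BLGGT}. By (4b), $\mathcal C_v$ contains $r|_{G_{K_v}}$.

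For $v\mid p$ and $t$ in the closed unit disc, put $r_v(t)=r'_v\oplus r''_v\langle\eps\rangle^t$, where $\langle\eps\rangle$ is the pro-$p$ part of $\eps$. Each Frobenius eigenline of $r_v(0)$ lies in one summand. So the chosen triangulation respects the direct sum, and twisting gives a triangulation of $r_v(t)$, with parameter $\delta_v(t)$. This parameter is regular. For $t\notin\Z$ a ratio between different summands has non-integral weight, and all other cases follow from (2). Thus all the points $(r_v(t),\delta_v(t))$ lie on one component $\mathcal Z_v$ of the trianguline variety, and on no other.

Take $y\in\mathfrak X_\infty$ equal to $r_v(j)$ at each $v\mid p$, and lying only on $\mathcal C_v$ at the other $v\in\Sigma$. By (4a), (P2) and (P3), we have $(y,\delta(j))\in X_p$. By (P1), $X_p$ contains the product of the polydisc, the $\mathcal C_v$ and the $\mathcal Z_v$. Hence $x\in Y'$.

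The weight of $x$ is algebraic, so classical points of $Y'$ accumulate at $x$. Each has a cuspidal base change. By \cite{Mok} it transfers to a cuspidal representation of $G$ with the same finite part and with discrete series at infinity. This contributes to $H^d$, so the point lies on $Y$. As $Y$ is closed, $x\in Y$.
\end{proof}

\begin{lem}\label{tri}
Let $x'=(r,\delta')\in Y$, where $\delta'_{v,i}=z^{-\kappa'_{i}}\operatorname{unr}(\varphi_{v,i})$ and each $(\kappa'_{\tau,i})_i$ is a rearrangement of $(\kappa_{\tau,i})_i$. Then $x'=x$. On a neighbourhood $\Sp A$ of $x$, the $(\varphi,\Gamma)$-module $\mathcal D$ of $r_A|_{G_{K_v}}$ has a triangulation with the universal parameter.
\end{lem}
\begin{proof}
Work on a neighbourhood $\Sp A$ of $x'$, with universal parameter $\delta^A$. The cohomology of $\mathcal D\otimes(\delta^A_1)^{-1}$ is computed by a perfect complex in degrees $0,1,2$, compatibly with base change \cite[\S4.4]{KPX}. Its $H^0$ is nonzero at classical points, hence also at $x'$.

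A nonzero map from the rank one module of $\delta'_1$ to $\mathcal D_{x'}$ places the $\varphi_1$-eigenline in $\operatorname{Fil}^{\kappa'_{\tau,1}}$ for each $\tau$. The jump on this line is the smallest weight $\kappa_{\tau,1}$. So $\kappa'_{\tau,1}=\kappa_{\tau,1}$, the map is saturated, and it is unique up to scalars.

After shrinking $\Sp A$, the complex thus begins with a free module of rank one. Its first differential vanishes at the classical points, so it is zero because $A$ is reduced. We obtain a map over $A$ which is saturated at $x'$, and hence everywhere after shrinking again. At classical points it is the first step of the triangulation. The quotient at $x'$ is again crystalline and non-critical, and we conclude by induction.
\end{proof}

\subsection{The Galois action on cohomology}
For a CM type $\Phi$ of $K$, put $\widehat G=\prod_{\tau\in\Phi}\GL_N$ and $V=\bigotimes_\tau\wedge^n$. The conjugates of the universal representation give $\varrho:G_{\wK}\to\widehat G(\TT_\m)$. Let $\mathcal J$ be the algebra of regular maps $\widehat G\to\End(V)$ which are equivariant for conjugation. It contains the invariant functions and the map $g\mapsto V(g)$. The next lemma supplies integral versions of the operators of \cite{XZ}.

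\begin{lem}\label{ops}
For a suitable $\Phi$, and after a Tate twist of the Galois action on the dual $H^\vee$, the following holds. Let $\gamma\in G_{\wK}$ be a Frobenius element above a prime $\ell$ which splits completely in $\wK$ and is prime to $\Sigma$. Then $\mathcal J$ acts on $H^\vee$ by continuous operators commuting with $G(\Q_p)$ and $\TT_\m$. The map $g\mapsto V(g)$ acts as $\gamma$, and an invariant function $f$ acts as $f(\varrho(\gamma))$.
\end{lem}
\begin{proof}
By \cite[\S8]{DHKZ}, the cohomology of a Shimura variety of Hodge type with coefficients in $\cO_E/p^j$ and infinite level at $\ell$ is, up to shift and twist, the stalk at the trivial bundle of $T_\mu\mathcal G$. Here $\mathcal G$ is a sheaf on $\operatorname{Bun}_G$ and $T_\mu$ is the geometric Hecke operator. This is compatible with $W_{\Q_\ell}$, with the adelic action on the tower, and with change of $j$. Apply it to our product of PEL type, and take invariants on cohomology under the adelic points of the auxiliary torus.

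Under the spectral action \cite[Ch.~X]{FS}, $T_\mu$ is given by the vector bundle of $V$ on the stack of $L$-parameters, with its tautological Weil group action. Evaluating an integral element of $\mathcal J$ on the image of $\gamma$ gives an endomorphism of this bundle. Invariant functions give excursion operators, which act at hyperspecial level by their Satake transforms \cite[\S IX.7]{FS}. Now pass to the limit and dualize. The normalizations only affect $\Phi$ and the Tate twist.
\end{proof}

\begin{lem}\label{big}
Let $y\in Y$ be classical, with weight outside a certain finite union of hyperplanes. Then the Zariski closure of the image of $\varrho_y$ contains $\widehat G^{\mathrm{der}}$. Moreover, every finite-dimensional Galois representation $\mathcal E$ dual to a subspace of the Hecke eigenspace $H[r_y]$ is a sum of copies of $V(\varrho_y)$.
\end{lem}
\begin{proof}
Let $\mathfrak s$ be the derived Lie algebra of the Zariski closure. The Hodge--Tate cocharacter lies in the sum of $\mathfrak s$ and its centralizer. There are finitely many conjugacy classes of semisimple subalgebras, so outside finitely many hyperplanes this sum has full rank. Then $\mathfrak s$ is the derived algebra of a Levi subalgebra.

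If this Levi is proper, $r_y$ is reducible on an open normal subgroup. The constituents are distinct by regularity, so $r_y$ is induced from a proper extension. By (1), this is $L=FK$ with $F$ mixed. Let $\sigma$ and $c$ generate $\Gal(L/K)$ and $\Gal(L/F)$. The automorphic representation of $r_y$ is then $\AI_L^K(\Pi')$ \cite{AC}, with $\Pi'^\vee\cong\Pi'^\theta$ for some $\theta\in\{c,c\sigma\}$.

The weights of $\Pi'$ at $\tau\theta$ are the negatives of those at $\tau$. So are the weights at $\bar\tau$, by purity \cite[Lem.~4.9]{Clo}. Since $F$ is mixed, both $c$ and $c\sigma$ occur as complex conjugations, and we can choose $\tau$ with $\bar\tau=\tau\theta\sigma$. The weights at $\tau\theta$ and $\tau\theta\sigma$ then agree, contradicting regularity. This proves the first claim.

The second is an argument in the style of \cite{Nek}. Let $\mathcal H$ be the Zariski closure of $G_{\wK}$ in $\GL(\mathcal E)\times\widehat G$. By Lemma \ref{ops}, Cayley--Hamilton and Chebotarev, for each $(h,g)\in\mathcal H$ the characteristic polynomial of $V(g)$ kills $h$. So the kernel $\mathcal N$ of $\mathcal H\to\widehat G$ is unipotent. The weights of a Levi subgroup of $\mathcal H$ on $\mathcal E$ are among those of the minuscule representation $V$, and its centre acts as on $V$. Hence $\mathcal E$ is a multiple of $V$ for this subgroup.

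If $\operatorname{Lie}\mathcal N\subset\End(\mathcal E)$ is nonzero, it has a vector of weight zero, because its weights lie in the root lattice. This gives $1\ne u\in\mathcal N$ commuting with a torus element $t$ for which $V(t)$ has distinct eigenvalues. Then $tu$ satisfies a separable polynomial on $\mathcal E$ without being semisimple. This is absurd, so $\mathcal N=1$.
\end{proof}

\begin{prop}\label{typic}
Near $x$ we have $M\cong M_0\otimes_AV(\varrho_A)$ as $A[G_{\wK}]$-modules, with trivial Galois action on $M_0$.
\end{prop}
\begin{proof}
By Lemma \ref{big}, the kernel of $A[G_{\wK}]\to\End_A(V_A)$ kills a Zariski dense set of fibres of the projective $A_0$-module $M$. So it kills $M$. The same lemma shows that this map becomes surjective over $\operatorname{Frac}A_0$. Thus $\End_A(V_A)$ acts on $M\otimes\operatorname{Frac}A_0$. Let $\mathcal B$ be the $A$-subalgebra which preserves $M$. By Morita equivalence, it suffices to show that $\mathcal B=\End_A(V_A)$.

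Let $f\in\mathcal J$ and let $\Delta(g)$ be the discriminant of $V(g)$. Since $f(g)$ commutes with $V(g)$, Cramer's rule gives $\Delta f=\sum c_iV^i$ with invariant functions $c_i$. Let $\gamma$ be as in Lemma \ref{ops}, with $\Delta(\varrho(\gamma))$ not a zero divisor in $A$. The identity shows that $f(\varrho(\gamma))$ acts on $M\otimes\operatorname{Frac}A_0$ as the operator of Lemma \ref{ops}. Hence $f(\varrho(\gamma))\in\mathcal B$.

Such $\gamma$ are dense in $G_{\wK}$, by Lemma \ref{big} applied to one point on each component of $\Sp A$. As $\mathcal B$ is closed, $f(\varrho(\gamma))\in\mathcal B$ for all $\gamma$. Now let $f(g)$ be the action on $V$ of the matrix $g_\tau$, viewed in the factor $\mathfrak{gl}_N$ of $\operatorname{Lie}\widehat G$. The matrices $\varrho(\gamma)_\tau$ span $\mathfrak{gl}_N(A)$, since $\bar r|_{G_{\wK}}$ is irreducible. So $\mathcal B$ contains the image of $\operatorname{Lie}\widehat G$, which generates $\End(V)$.
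\end{proof}

\subsection{Proof of Theorem \ref{alt}}
Let $\p\subset\TT$ be the ideal of $x$, and let $\nu_0\varphi$ be its character in the Jacquet module. Let $\chi$ be the infinitesimal character of $\Delta(\nu_0)$. Only the summand $H$ of completed cohomology contributes to the spaces $J^{a,b}(\nu)$. The higher $\bb$-cohomology of $H^{\la}$ vanishes, as it does for the locally analytic functions on $G(\Z_p)$. So Lemma \ref{tri} gives the first hypothesis of Proposition \ref{crit}.

Now replace $A_0$, $A$, $M$ and $M_0$ by their completions at $x$ after extending scalars to $\C_p$. Then $J^{0,d}(\nu_0)$ is dual to $M/\m_{A_0}M$. The algebra $Z_\mu$ acts on $M$, and $Z$ acts through the weight.

Let $\Theta_\tau\in\mathfrak{gl}_N(A)$ be the Sen operator of the $\tau$-component of $\varrho_A$. By Lemma \ref{tri} we may take it upper triangular. Its diagonal entries $k_{\tau,i}$ lie in $A_0$, and up to signs and constants they are the coordinates of the weight. By Proposition \ref{typic}, the Sen operator of $M$ is the action of $(\Theta_\tau)_\tau$ on $V$. Its eigenvalues are the distinct elements $\sum_\tau\sum_{i\in I_\tau}k_{\tau,i}$, indexed by tuples $I=(I_\tau)$ of $n$-element subsets of $\{1,\dots,N\}$.

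The algebra $Z_\mu\otimes_Z\operatorname{Frac}A_0$ is a product of fields indexed by the same tuples, and $\mu$ separates them. So Theorem \ref{RC}(3) determines the action of all of $Z_\mu$. On the $I$-eigenspace, $z$ acts by its value $z(I)\in A_0$ at the point with blocks $(k_{\tau,i})_{i\in I_\tau}$ and $(k_{\tau,i})_{i\notin I_\tau}$. Over $Z$, the algebra $Z_\mu$ is generated by the power sums $\sum_{i\in I_\tau}k_{\tau,i}^j$. As $M$ is torsion free, such a power sum acts as the matrix $\Theta_\tau^j\in\mathfrak{gl}_N(A)$ does on $V_A$.

Thus $Z_\mu$ acts on $M=M_0\otimes V_A$ through $V_A$, by triangular matrices with diagonal entries $z(I)$. Since $r$ is crystalline, each $\Theta_\tau$ is semisimple modulo $\m_A$. Hence $Z_\mu$ acts semisimply on $V_A/\m_AV_A$.

By (2), each Hodge--Tate weight of $r$ occurs at most twice. So we can choose $I$ such that $I_\tau$ contains exactly one index from each repeated pair. At $x$ this defines a $W_\mu$-regular point $\lambda$ over $\chi$. The summand $V_\lambda$ of $V_A$ at $\lambda$ is nonzero, and $\m_\lambda V_\lambda\subset\m_AV_\lambda$. Triangularity gives an $A$-linear surjection $l:V_\lambda\to A$ with $l(\m_\lambda V_\lambda)\subset\m_{A_0}A$.

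Choose $e\in V_\lambda$ with $l(e)=1$, and a nonzero $m_0$ in the socle of $\overline M_0=M_0/\m_{A_0}M_0$. Then $\m_\lambda$ kills $m_0\otimes e$. Applying $1\otimes l$ shows that $m_0\otimes e\notin\m_\lambda(\overline M_0\otimes V_\lambda)$. So this vector spans a direct summand of the $Z_\mu$-module $M/\m_{A_0}M$. By Proposition \ref{crit}, $\p$ is coherent.

Coherent cohomology is computed by automorphic forms \cite{Su}. So $\p$ occurs in the $U^p$-invariants of an automorphic representation $\pi_G$ of $G$ whose infinitesimal character is integral and $W_\mu$-regular. Apply \cite{Mok} to its cuspidal support. At almost all split places, $\iota r\otimes|\cdot|^{(N-1)/2}$ then matches an isobaric sum of two kinds of terms:
\begin{itemize}
\item pairs $\Xi|\cdot|^{t}\boxplus\Xi^{c,\vee}|\cdot|^{-t}$, with $\Xi$ unitary cuspidal and $t$ real;
\item strings $\Pi_i|\cdot|^{(b-1)/2}\boxplus\dots\boxplus\Pi_i|\cdot|^{(1-b)/2}$ from a discrete parameter of an even quasi-split unitary group.
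\end{itemize}
Taking the determinant of each cuspidal term at a place as in (3) shows that $t=0$ and $b=1$ throughout.

By purity, $\Xi$ and $\Xi^{c,\vee}$ have the same weights. Since multiplicities are at most two, $\Xi$ is regular, and has a Galois representation by \cite{HLTT}. Each $\Pi_i$ has a pole in its $\As^-$ $L$-function. It is thus weakly regular and odd, after twisting by a character extending $\eta_{K/K^+}$ if its rank is odd. So it has a Galois representation by Theorem \ref{BP}.

As $r$ is irreducible, the sum consists of a single $\Pi=\Pi_i$. Hence $\pi_G$ is cuspidal, and it agrees with $\Pi$ at split places. The definitions of $U^p$ and $\TT$ give \eqref{lgc} away from the auxiliary prime. Changing that prime, and using strong multiplicity one, gives it at all split $v\nmid p$.\qed

\section{Galois representations over mixed fields}

Here we attach Galois representations to $\pi$, by applying Theorem \ref{BP} to the inductions of many twists. The device of varying the twist is familiar from \cite{HLTT}.

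\subsection{Separating the two summands}
Let $K$ be a CM field, $F/K^+$ a mixed quadratic extension, and $L=FK$. As before, $\sigma$ and $c$ generate $\Gal(L/K)$ and $\Gal(L/F)$. For $\Pi'$ cuspidal on $\GL_n(\A_L)$, we have
\begin{equation}\label{asai}
L(s,\AI_L^K\Pi',\As^-)=L(s,\Pi',\As^-_{L/L^c})\,L(s,\Pi',\As^-_{L/L^{c\sigma}}).
\end{equation}
For unitary $\Pi'$, neither factor vanishes at $s=1$ \cite{Sha}.

\begin{lem}\label{sep}
Suppose that $\Pi=\AI_L^K\Pi'$ is cuspidal, weakly regular and odd. Then $r_\iota(\Pi)|_{G_L}=r'\oplus r'^\sigma$, where $r'$ matches $\Pi'|\cdot|^{(1-2n)/2}$ above every prime $\ell\ne p$ at which $L$ and $\Pi'$ are unramified.
\end{lem}
\begin{proof}
Put $r=r_\iota(\Pi)|_{G_L}$, and let $A_w$ be the desired multiset of eigenvalues at $w$. Let $Q$ be a finite set of places as in the statement, with $\sigma w\ne w$. We first find a subrepresentation of $r$ with eigenvalues $A_w$ for all $w\in Q$.

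Adjoin to $K$ an imaginary quadratic field, ramified at a new prime, in which the primes below $Q$ split. This preserves the hypotheses and the image of $r$. So we may assume that the places of $Q$ are split completely over $K^+$. Choose $\theta\in\{c,c\sigma\}$ whose factor in \eqref{asai} has a pole.

By Grunwald--Wang, there is a character $\chi_1$ of $L$ of arbitrarily large prime order, unramified above the primes below $Q$, with the following properties. If $\chi=\chi_1/\chi_1^\theta$ and $\eta=\chi/\chi^\sigma$, then $\eta(w)\ne1$ for $w\in Q$, and $\eta$ is ramified above a prime where $r$ and $\Pi'$ are not.

Then $\AI(\Pi'\otimes\chi)$ is cuspidal, weakly regular and odd. Restrict its Galois representation to $G_L$ and twist by $(\chi^\sigma)^{-1}$. The result has eigenvalues $\eta(w)A_w\sqcup A_{\sigma w}$, so it agrees with $r$ on $\ker\eta$. Since $r(\ker\eta)=r(G_L)$, it has the form $\bigoplus_a r_a\otimes\eta^a$ with $r=\bigoplus_a r_a$. If the order is large enough, no ratio of eigenvalues of $r(\Frob_w)$ is a nontrivial power of $\eta(w)$. Then $r_1(\Frob_w)$ has eigenvalues $A_w$ for $w\in Q$.

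There are finitely many subrepresentations of $r$ up to isomorphism, so one of them, $r'$, works for every $Q$. By Chebotarev, $r=r'\oplus r'^\sigma$. At a place with $\sigma w=w$ the two summands have the same eigenvalues, which must therefore be $A_w$.
\end{proof}

\subsection{The compatible system of $\pi$}\label{system}
Let $F/F^+$ be mixed, and let $\pi$ be regular algebraic, cuspidal, and not automorphically induced. As $F$ has a real place, the central character $\omega_\pi$ is a power of the norm times a character of finite order. At all real places it is the same algebraic character of $\mathbf R^\times$.

Let $D_0\equiv3\bmod4$ be a large prime. Put $K_0=\Q(\sqrt{-D_0})$ and $L_0=FK_0$. For a suitable algebraic character $\psi_0$ of $K_0$, the product of $\omega_\pi$ and $(\psi_0\circ N_{L_0/K_0})|_{\A_F^\times}$ has finite order and is trivial at infinity. Such a character extends to one of finite order on $L_0$, because the kernel of the transfer $G_F^{\mathrm{ab}}\to G_{L_0}^{\mathrm{ab}}$ is generated by complex conjugations. We thus get an algebraic character $\psi$ of $L_0$, equal to $\psi_0\circ N_{L_0/K_0}$ up to finite order, with
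\[\psi|_{\A_F^\times}=\omega_\pi^{-1}.\]

We are free to multiply $\psi$ by $\chi_1/\chi_1^c$ with $\chi_1$ of finite order. We always arrange that $\psi/\psi^\sigma$ is ramified above a prime where $\pi$ and $L_0$ are not. The representation $\pi_{L_0}\otimes\psi$ is unitary, and its $\As^-$ $L$-function for $L_0/F$ is $\zeta_F(s)L(s,\operatorname{Ad}\pi\otimes\eta_{L_0/F})$. By \eqref{asai}, its induction to $F^+K_0$ is cuspidal, weakly regular and odd.

\begin{prop}\label{rho}
For each $p$ and $\iota$ there is a semisimple $\rho:G_F\to\GL_2(\overline\Q_p)$ matching $\rec^T(\pi_v)$ above every prime $\ell\ne p$ at which $F$ and $\pi$ are unramified. Moreover:
\begin{enumerate}
\item The Hodge--Tate weights of $\rho$ at each embedding are distinct, and bounded independently of $p$.
\item Suppose that $p$ splits completely in $F$, and that $\pi_v$ is unramified with $\alpha_v\ne\beta_v$ for all $v\mid p$. Then $\rho$ is crystalline at these places, with Frobenius eigenvalues matching $\rec^T(\pi_v)$.
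\item For $p$ in a set of density one, $\rho$ has Zariski dense image in $\PGL_2$, and the image of $\bar\rho$ contains a conjugate of $\SL_2(\F_p)$.
\end{enumerate}
\end{prop}
\begin{proof}
Lemma \ref{sep} gives, after untwisting, a representation of $G_{L_0}$ attached to $\pi_{L_0}$. By Chebotarev it is independent of $\psi$, invariant under $\Gal(L_0/F)$, and compatible with changing $D_0$. The patching lemma \cite{Sor} produces $\rho$. To check it above a given $\ell$, take $\ell$ split in $K_0$ and $\psi$ unramified above $\ell$.

At the embedding below $\tau$ and $\tau\sigma$, the induction of $\rho\otimes\psi$ has weights $a\pm m_\tau/2$ and $a\pm m_{\tau\sigma}/2$, with $m_\tau,m_{\tau\sigma}\ge1$. Also $\det(\rho\otimes\psi)$ has weight $2a$ at $\tau$. This gives (1).

For (2), take $p$ split in $K_0$ and $\psi$ unramified above $p$. Choose the values of $\psi$ there so that the four Satake parameters of the induction are distinct, and so that the two coming from $w$ are the only pair with their product. Then apply Theorem \ref{BP}(3) and compare determinants.

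The $\rho$ form an extremely weakly compatible system in the sense of \cite[\S7.1]{ACC}. It is irreducible because $\pi$ is cuspidal, not induced because $\pi$ is not, and not Artin up to twist by (1). So (3) follows from \cite[Lem.~7.1.1--7.1.3]{ACC}.
\end{proof}

\section{Automorphy of symmetric powers}

We now prove Theorem \ref{C} by constructing the data needed for Theorem \ref{alt}.

\subsection{Auxiliary fields and primes}\label{aux}
Keep the notation of \S\ref{system}. Fix $n_0\ge2$, the prime $D_0$, and a prime $\ell_0>2n_0$. Choose $\psi$ so that $\psi/\psi^\sigma$ has order $\ell_0$ on inertia at a place $w_0$, above a prime where $\pi$ and $L_0$ are unramified. Fix an algebraic character $\xi$ of $K_0$ with $\xi|_{\A_\Q^\times}=\eta_{K_0/\Q}|\cdot|^{-1}$.

Let $D_1\equiv3\bmod4$ be any large prime such that all primes at which $L_0$, $\pi$, $\psi$ or $\xi$ ramify split in $\Q(\sqrt{-D_1})$. Put
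\[K=F^+(\sqrt{-D_0},\sqrt{-D_1}),\qquad L=FK.\]
Then $K/K^+$ is unramified at all finite places. Let $c$ generate $\Gal(L/FK^+)$. For $2\le n\le n_0$, and a finite order character of $L$ of the form $\chi=\chi_1/\chi_1^c$, set
\[r_{n,\chi}=\Ind_{G_L}^{G_K}\bigl(\Sym^{n-1}(\rho\otimes\psi)\otimes\chi\bigr)\otimes\xi^n .\]

The tensor induction of $\rho\otimes\psi$ from $L$ to $FK^+$ contains $\det\rho\cdot\omega_\pi^{-1}\eta=\eps^{-1}\eta$, where $\eta=\eta_{K/K^+}$. So the tensor induction of $r_{n,\chi}$ to $K^+$ contains $(\eps^{-1}\eta)^{2n-1}$, which is trivial on complex conjugations. Thus $r_{n,\chi}^c\cong r_{n,\chi}^\vee\eps^{1-2n}$, and this polarization is totally odd in the sense of \cite[\S2.1]{BLGGT}.

\begin{lem}\label{prime}
There are arbitrarily large primes $p$, split completely in $L$, with the following properties.
\begin{enumerate}
\item For $v\mid p$, $0<i<n_0$ and $|k|\le1$, the number $(\alpha_v/\beta_v)^ip^k$ is not a root of unity.
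\item There is a finite extension $K^{\mathrm{av}}/\wK(\zeta_p)$, Galois over $\Q$, such that the following holds. Let $K'\supset\wK$ be CM, Galois over $\Q$, and linearly disjoint from $K^{\mathrm{av}}$ over $\wK$. Then $\bar r_{n,1}$ satisfies hypothesis (1) of Theorem \ref{alt} over every field between $K$ and $K'$, for $2\le n\le n_0$.
\end{enumerate}
\end{lem}
\begin{proof}
The numbers in (1) have bounded degree, so only finitely many roots of unity are possible. For an auxiliary coefficient prime, $(\rho,\eps)$ has Zariski dense image in $\PGL_2\times\mathbf G_m$. By Chebotarev, (1) fails only on a set of density zero. So we can take $p$ large, split completely in $L$ and in the coefficient field of $\pi$, and satisfying both (1) and Proposition \ref{rho}(3). Then $\bar\rho$ takes values in $\GL_2(\F_p)$.

Let $L_1\supset L\wK$ be a Galois extension of $\Q$, independent of $p$, which trivializes $\psi/\psi^\sigma$ and the finite order part of $\omega_\pi$. For large $p$, the group $\bar\rho(G_{L_1(\zeta_p)})$ still contains $\SL_2(\F_p)$. Let $K^{\mathrm{av}}$ be the Galois closure of the extension of $L_1(\zeta_p)$ cut out by $\bar\rho$, $\bar\psi$ and $\bar\xi$. Passing from $\wK$ to $K'$ changes none of the images below.

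Let $\Gamma\subset\bar r_{n,1}(G_{L\wK(\zeta_p)})$ be generated by the elements of $p$-power order and by inertia at $w_0$. The former act irreducibly on each of the two summands. The latter acts on them by scalar characters whose ratio has order $\ell_0$. So the summands are irreducible and non-isomorphic for $\Gamma$. They are exchanged by $G_{\wK(\zeta_p)}$, since a CM field cannot contain $F$. This proves irreducibility.

As $p$ and $\ell_0$ exceed $2n$, the group $\Gamma$ preserves each block of any system of imprimitivity. The blocks of a nontrivial system are therefore the two summands, and the inducing field is the compositum with $F$.

Finally, consider the joint projective image of $G_{L_1}$ under all conjugates of $\bar\rho$. Its intersection with $\prod\PSL_2(\F_p)$ surjects onto each factor, so is perfect. Its abelianization thus has exponent at most $2$. Hence there is $g\in G_{L_1}$ with trivial projective image and $\bar\eps(g)^2\ne1$. The conjugates of $\bar\rho$ send $g$ to scalars with a common square. So $\bar r_{n,1}$ is scalar on every $G_\Q$-conjugate of $g^2$. A prime split in $K'$, with the same Frobenius class in $K^{\mathrm{av}}$ as $g^2$, shows decomposed genericity.
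\end{proof}

\subsection{The potential automorphy theorem}

\begin{thm}\label{pot}
Let $p$ be a sufficiently large prime as in Lemma \ref{prime}, let $2\le n\le n_0$, and let $\ell\ne p$ be a prime. There are a character $\chi$ as above and a CM field $K'\supset K$, Galois over $\Q$, with the following properties.
\begin{enumerate}
\item $r_{n,\chi}|_{G_{K'}}$ is unipotently ramified above $\ell$.
\item If $K\subset K_1\subset K'$ with $K'/K_1$ soluble, then $r_{n,\chi}|_{G_{K_1}}$ satisfies the hypotheses, and hence the conclusions, of Theorem \ref{alt}.
\item For such $K_1$, the resulting cuspidal representation is induced from a cuspidal representation of $\GL_n(\A_{FK_1})$. The latter matches a twist of $\Sym^{n-1}\rho$ by an algebraic character, up to a power of the norm, at almost all places.
\end{enumerate}
\end{thm}
\begin{proof}
Let $v\mid p$. Since $v$ splits in $L$, we have $r_{n,1}|_{G_{K_v}}=r'_v\oplus r''_v$, with $K_v=\Q_p$. By Proposition \ref{rho}, each summand is crystalline with distinct weights in a Fontaine--Laffaille interval. So each is potentially diagonalizable \cite[Lem.~1.4.3]{BLGGT}. For a large multiple $j$ of $p-1$, the representation $r'_v\oplus r''_v\eps^j$ is then a potentially diagonalizable lift of $\bar r_{n,1}|_{G_{K_v}}$ of regular weight.

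By \cite[Thm.~4.3.1]{BLGGT}, $\bar r_{n,1}$ has a polarized lift $s_0$ on the components of these local lifts, at one $v$ in each conjugate pair. Choose a totally real Galois field, linearly disjoint from $K^{\mathrm{av}}$, whose completions above $\ell$ are large enough to make $r_{n,1}$ unipotently ramified. Apply \cite[Thm.~4.5.1]{BLGGT} to $s_0$ over the compositum of this field with $\wK$. We obtain $K'$ as in Lemma \ref{prime}(2), with $s_0|_{G_{K'}}$ automorphic.

We have no control of the residue degrees of $K'$ above $p$, and we use $\chi$ to keep the Frobenius eigenvalues apart. We may assume that $p$ does not divide the class number $h$ of $L$. For one $w\mid p$ in each $\Gal(L/K^+)$-orbit, let $a_w$ generate the ideal $(w\cdot\sigma cw/(cw\cdot\sigma w))^h$. These elements are independent modulo units and $p$th powers.

Given $e\ge 1$, Kummer theory and Chebotarev give a degree one prime $\q\nmid p\ell$ of $L$ with $N\q\equiv1\bmod p^e$, modulo which all units are $p^e$th powers and no $a_w$ is a $p$th power. A character of $(\cO_L/\q)^\times$ of order $p^e$ extends to a ray class character $\chi_1$ of $p$-power order. Put $\chi=\chi_1/\chi_1^c$. Then $\chi(w)/\chi(\sigma w)$ has order $p^e$ for every $w\mid p$.

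Put $r=r_{n,\chi}$. It has the same reduction as $r_{n,1}$, is ramified only at places split over $K^+$, and satisfies (1). We check the hypotheses of Theorem \ref{alt} over $K_1$.

Hypothesis (1) is Lemma \ref{prime}(2). In hypothesis (2), the condition within a summand is Lemma \ref{prime}(1). The condition between summands excludes finitely many values of $\chi(w)/\chi(\sigma w)$, so it holds for all $K_1$ once $e$ is large. Over $\Q_p$, a basis of Frobenius eigenvectors can be ordered so that its flag is in general position with respect to the Hodge filtration. This is a non-critical refinement, and it remains so over any extension.

The representation $\pi^u_L$ is tempered on a set of lower density at least $34/35$ \cite{KS}. So it is tempered at both $w$ and $\sigma w$ for infinitely many $w$ of degree one. This gives hypothesis (3).

For each ramified $v\nmid p$, there is a component of the lifting space through $r|_{G_{K_v}}$ in which the points with the same restriction to inertia as $r$ are Zariski dense \cite[\S3]{Sho}. On it the conductor is at most that of $r$, over every extension of $K_v$. Apply \cite[Thm.~4.3.1]{BLGGT} again, to a point lying only on this component, and at $p$ to the local lifts $r'_v\oplus r''_v\eps^j$ formed from $r$. The resulting lift $s$ is automorphic over $K'$ by \cite[Thm.~4.2.1]{BLGGT}, and over $K_1$ by \cite[Lem.~2.2.2]{BLGGT}. This is hypothesis (4), and proves part (2).

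The cuspidal representation so obtained is invariant under twisting by $\eta_{FK_1/K_1}$. So it is $\AI(\Pi')$ with $\Pi'$ cuspidal \cite{AC}. By Lemma \ref{sep}, $\Pi'$ matches one of the two irreducible summands of $r|_{G_{FK_1}}$. Replacing $\Pi'$ by $\Pi'^\sigma$ if necessary gives (3).
\end{proof}

Theorem \ref{C} follows by taking $n=k+1$ and $K_1=K'$, and untwisting.

\section{Applications}

We deduce Theorems \ref{A} and \ref{B} from Theorem \ref{pot} and Brauer induction. For $K'$ as in that theorem, write
\begin{equation}\label{brauer}
1=\sum_ib_i\Ind_{G_{L_i}}^{G_L}\chi_i,
\end{equation}
where $b_i\in\Z$, $L_i=FK_i$ with $K'/K_i$ soluble, and the $\chi_i$ have finite order.

\subsection{The Ramanujan Conjecture}
At a place conjugate to $v$ over $F^+$ the representation $\pi$ may be special, so the induced representation need not become unramified. We use the conductor bound in \eqref{lgc} instead, in the spirit of the control of monodromy by level in \cite{Mat}.

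\begin{thm}\label{ram}
Let $F$ be a quadratic extension of a totally real field and let $\pi$ be regular algebraic and cuspidal on $\GL_2(\A_F)$. Then $\pi^u_v$ is tempered for all finite $v$.
\end{thm}
\begin{proof}
By \cite{Bla,Mat} we may assume that $F$ is mixed, and the case of induced $\pi$ is clear. If $\pi^u_v$ is not tempered, it is a unitary twist of $|\cdot|^{\theta}\boxplus|\cdot|^{-\theta}$ with $0<\theta<1/2$. Let $\ell$ be the residue characteristic of $v$. In \S\ref{aux} take $n_0>2+1/(2\theta)$, choose $D_1$ so that $\ell$ splits in $\Q(\sqrt{-D_1})$, and fix $p\ne\ell$.

The \emph{exponents} of a Weil--Deligne representation are the real numbers $e$ for which a Frobenius lift has an eigenvalue of absolute value $q^{-e}$, counted with multiplicity. For Galois representations we apply $\iota$ and normalize the determinant to be unitary. The set of exponents is unchanged by restriction and induction.

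We first show that $\rho$ has exponents $\pm\theta$ at some place above $\ell$. Apply Theorem \ref{pot} with $n=2$. By \eqref{brauer}, there are unitary cuspidal representations $\Pi'_i$ of $\GL_2(\A_{L_i})$, twists of those in Theorem \ref{pot}(3), with
\[L^{S}(s,\pi^u_L\otimes\omega)=\prod_iL^{S}(s,\Pi'_i\otimes\omega\circ N_{L_i/L})^{b_i}\]
for a finite set of places $S$ and all characters $\omega$ of finite order. Fix $w\mid v$, and assume $w\in S$. Choose $\omega$ to make $\pi^u_{L,w}\otimes\omega_w$ unramified, and to be highly ramified at the other finite places of $S$.

Compare the functional equations. The $\gamma$-factors at those other finite places are monomials. The zeros and poles of the archimedean factors have bounded imaginary part, while those of the factors above $w$ are periodic. So the factors above $w$ on the two sides have the same divisor.

On the left there is a zero with real part $\theta$. The $\gamma$-factor of a generic unitary representation of $\GL_2$ has no pole with real part less than $1/2$. So some $\Pi'_i$ has a $\gamma$-factor above $w$ with such a zero, and thus has exponents $\pm\theta$ there. By \eqref{lgc}, $\rho|_{G_L}$ has exponents $\pm\theta$ at $w$ or at $\sigma w$. Its monodromy there vanishes, as $2\theta\ne1$.

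Now apply Theorem \ref{pot} with $n=n_0$ and the same $p$, obtaining $r$ and $\Pi$ over $K'$. Let $u$ be a place of $K'$ above the place of $K$ below $w$. Since $r$ is unipotently ramified at $u$, \eqref{lgc} shows that
\[\dim\ker\mathsf N_r\le\dim\ker\mathsf N_{\Pi_u},\]
where $\mathsf N$ denotes monodromy. As $\Pi_u$ is generic and unitary, each of its segments is centred at an exponent in $(-1/2,1/2)$. So each contributes an exponent in $[-1/2,1/2]$. If $\epsilon(\cdot)$ counts the exponents in this interval, we get $\dim\ker\mathsf N_r\le\epsilon(r)$.

Over an extension of $K'_u$, write $r=r'\oplus r''$, with $r'$ coming from the place just found. Then $\dim\ker\mathsf N_{r'}=n$. The exponents of $r'$ are distinct odd multiples of $\theta$, so $\epsilon(r')\le1+1/(2\theta)$.

If $\mathsf N_{r''}=0$, then $\epsilon(r'')\le\dim\ker\mathsf N_{r''}$. Otherwise $r''$ is a twist of the $(n-1)$st symmetric power of a special representation, so $\epsilon(r'')\le2$ and $\dim\ker\mathsf N_{r''}=1$. In both cases $n\le2+1/(2\theta)$, a contradiction.
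\end{proof}

\subsection{The Sato--Tate conjecture}

\begin{thm}\label{st}
Let $F/F^+$ be mixed, and let $\pi$ be regular algebraic, cuspidal, and not automorphically induced. Let $\omega$ be the central character of $\pi^u$, of order $a$. Then the classes $\diag(\alpha_v,\beta_v)$, ordered by $q_v$, are equidistributed in $\mathrm{ST}(\pi)=\{g\in U(2):(\det g)^a=1\}$.
\end{thm}
\begin{proof}
The classes lie in $\mathrm{ST}(\pi)$ by Theorem \ref{ram}. The irreducible representations of this group are the $\Sym^k\otimes\det^b$. We must show that
\[f(v)=\omega(v)^b\operatorname{tr}\Sym^k\diag(\alpha_v,\beta_v)\]
has mean zero whenever this representation is nontrivial. For $k=0$ this is Chebotarev's theorem, so let $k\ge1$.

By Theorem \ref{pot} and \eqref{brauer}, the corresponding partial $L$-function over $L$ is a product of integer powers of standard $L$-functions of unitary cuspidal representations of $\GL_{k+1}$. It is thus holomorphic and nonzero on $\operatorname{Re}s\ge1$. By \cite[Ch.~I, Appendix]{Ser}, its coefficients have mean zero over the places of $L$. Let $\eta_0$ and $\eta_1$ be the characters of $F(\sqrt{-D_0})/F$ and $F(\sqrt{-D_1})/F$. We have shown that $f(1+\eta_0)(1+\eta_1)$ has mean zero over the places of $F$.

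Fix $D_0$ and average this over $J$ admissible values of $D_1$. The average of $J$ distinct quadratic characters has mean square $1/J$, and $f$ is bounded. By Cauchy--Schwarz, letting $J\to\infty$ shows that $f(1+\eta_0)$ has mean zero. The same averaging over $D_0$ shows that $f$ has mean zero.
\end{proof}

\end{document}
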